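\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\newcommand{\sO}{\mathcal O}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\myB}{\mathbf B}
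\newcommand{\myR}{\mathbf R}
\newcommand{\fram}{\mathfrak m}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\Xb}{\overline X}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Very free curves on globally $+$-regular varieties]{Very free curves and fundamental groups of globally $+$-regular varieties in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the geometric generic fiber of a projective globally $+$-regular scheme of mixed characteristic has generically ample tangent sheaf. This holds in every dimension and residue characteristic, with no $\bQ$-Gorenstein hypothesis. It follows that the smooth locus carries very free curves, has no pluridifferential forms, and has finite topological fundamental group. We also prove that the anticanonical divisor is pseudo-effective.
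\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Much of the geometry of a complex log Fano variety is visible on its smooth locus. The tangent sheaf is ample on a general complete intersection curve of high degree \cite{CP19,Ou23}, the smooth locus contains curves which deform very freely \cite{JLR25}, and its topological fundamental group is finite. The last statement, known as the Gurjar--Zhang conjecture, was proved by Braun \cite{Bra21}, after Xu had treated the \'etale fundamental group \cite{Xu14}. None of these properties follows from rational connectedness. For example, if $A$ is the elliptic curve with an automorphism $i$ of order four, then $(A\times A)/\langle (i,i)\rangle$ is a rational surface with klt singularities for which all three fail.

In characteristic $p>0$ the role of log Fano varieties is played by globally $F$-regular ones \cite{SS10}. Their smooth loci have finite \'etale fundamental group \cite{CRST18}. Jovinelly, Lehmann and Riedl recently showed that every quotient of their tangent sheaf has pseudo-effective first Chern class \cite{JLR26}. They also showed that this class can be numerically trivial, so that in general very free curves exist only on a purely inseparable cover.

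In mixed characteristic the corresponding notion was introduced in \cite{BMP23}; see also \cite{TY23}. A normal integral scheme $X$, whose closed points have positive residue characteristic, is \emph{globally $+$-regular} if $\sO_X\to h_*\sO_Y$ splits for all finite covers $h\colon Y\to X$. The definition provides no boundary divisor, and the generic fiber has no Frobenius, so neither of the methods above applies. If \cite[Conjecture 6.17]{BMP23} holds for $X$, then the generic fiber is log Fano and has the three properties we began with. Our goal is to establish these properties unconditionally.

Throughout the introduction, $R$ is an excellent domain of characteristic zero with a dualizing complex, all of whose closed points have positive residue characteristic. We fix a globally $+$-regular projective $R$-scheme $X$ with $H^0(X,\sO_X)=R$. We write $\Xb$ for its geometric generic fiber and assume that $n=\dim \Xb\geq 1$.

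\begin{theoremA}[Theorem \ref{thm:ample}]
The tangent sheaf of $\Xb$ is generically ample. That is, for all ample divisors $H_1,\dots,H_{n-1}$ and every nonzero torsion-free quotient $\mathcal Q$ of $T_{\Xb}$,
\[
c_1(\mathcal Q)\cdot H_1\cdots H_{n-1}>0 .
\]
\end{theoremA}

Thus the numerically trivial quotients found in \cite{JLR26} do not occur on generic fibers in mixed characteristic, however small the residue characteristic is. For $\mathcal Q=T_{\Xb}$ we can test against all movable curves.

\begin{theoremB}[Theorem \ref{thm:psef}]
The Weil divisor $-K_{\Xb}$ is pseudo-effective and not numerically trivial.
\end{theoremB}

The closest earlier work in mixed characteristic is that of \"Ozavc{\i}, Patakfalvi, Tucker, Waldron and Xu \cite{OPTWX26} on rational chain connectedness. They assume that $K_X+\Delta$ is $\bQ$-Cartier for a globally $+$-regular pair $(X,\Delta)$. Over a discrete valuation ring they treat $n\leq 2$ and $p>5$. Over bases with dense closed points they treat all dimensions, assuming either a perturbed form of global $+$-regularity or non-vanishing in characteristic zero. We use none of these hypotheses, and the surface above shows that Theorem A goes beyond rational connectedness; see Remark \ref{rem:rc}.

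\subsection{Applications to curves and fundamental groups}
Following \cite{JLR26}, a morphism $s\colon C\to \Xb^{\sm}$ from a smooth projective connected curve is \emph{very free} if every nonzero quotient bundle of $s^*T_{\Xb}$ has slope at least $2g(C)+1$. By a \emph{complex model} of $\Xb$ we mean a complex variety obtained by descending $\Xb$ to a finitely generated field and embedding that field in $\bC$. Combining Theorem A with the method of \cite{JLR25} gives the analog of the Gurjar--Zhang conjecture.

\begin{theoremC}[Theorem \ref{thm:free}]
The following hold.
\begin{enumerate}
\item $H^0(\Xb^{\sm},\Omega^{\otimes j})=0$ for all $j\geq 1$.
\item $\Xb^{\sm}$ carries a very free curve.
\item The smooth locus of every complex model of $\Xb$ has finite topological fundamental group.
\end{enumerate}
\end{theoremC}

\subsection{Outline of the proof}
Suppose that Theorem A fails. The positive part of the Harder--Narasimhan filtration of $T_{\Xb}$ then defines a rational fibration $\Xb\dashrightarrow Z$. The determinant $\sL$ of its saturated conormal sheaf has non-negative degree. We pull back finite covers of $Z$ to $X$, split them there, and restrict the splittings to a variety $W$ which is generically finite over $Z$ and fibered in curves $C$.

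The main point is that the restricted splittings have poles bounded independently of the cover. Along horizontal divisors the bound is $K_C-\sL$. Along vertical divisors it is a power of $p$. On the other hand, finite covers make the first cohomology of the structure sheaf of a model of $C$ arbitrarily divisible by $p$. Together these facts show that no power of $\sL|_C$ has a section. The Hodge index theorem then forces $\sL|_C$ to be torsion, which is a contradiction.

\subsection{Technical notes}
\begin{enumerate}
\item We only need splittings up to a fixed power of $p$; see Setting \ref{set:main}.
\item The fibration need not be almost holomorphic, and $K_X$ need not be $\bQ$-Cartier. We therefore control splittings on blow-ups of $X$ through $\pi^!\sO_X$ rather than through discrepancies.
\item The very free curves in Theorem C may have positive genus. We do not prove that $-K_{\Xb}$ is big, and we make no claim about the tangent sheaves of the special fibers.
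\end{enumerate}

\section{Preliminaries}

\emph{A variety is an integral separated scheme of finite type over a field. A finite cover is a finite surjective morphism from a normal integral scheme. An alteration is a proper, surjective, generically finite morphism from a normal integral scheme. When $X$ has function field $F$, we fix an algebraic closure $\overline F$, and all covers and alterations of $X$ come with an embedding of their function field in $\overline F$. Results on complex varieties are applied over other algebraically closed fields of characteristic zero by the Lefschetz principle.}

\subsection{\texorpdfstring{$+$}{+}-stable sections}
Let $X$ be a normal integral scheme, proper over a complete Noetherian local domain of residue characteristic $p>0$. By duality for finite morphisms, the $+$-stable sections of $\sO_X$ defined in \cite[Definition 4.2]{BMP23} are
\[
\myB^0(X,\sO_X)=\bigcap_{h\colon Y\to X\ \mathrm{finite}}\im\Big(\Hom(h_*\sO_Y,\sO_X)\xrightarrow{\ \psi\mapsto\psi(1)\ }H^0(X,\sO_X)\Big).
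\]

\begin{setting}\label{set:main}
Let $(V,\fram)$ be a complete discrete valuation ring of mixed characteristic $(0,p)$, with fraction field $K$. Let $X$ be a normal integral scheme, flat and projective over $V$, such that
\[
H^0(X,\sO_X)=V\qquad\text{and}\qquad \myB^0(X,\sO_X)\neq 0 .
\]
We write $F$ for the function field of $X$. The geometric generic fiber $\Xb=X_{\overline K}$ is a normal projective variety, and we assume that its dimension $n$ is positive.
\end{setting}

\begin{remark}\label{rem:reduce}
It suffices to prove Theorems A, B and C in Setting \ref{set:main}. Indeed, the ring $R=H^0(X,\sO_X)$ of the introduction is normal, and it has a height one prime $\mathfrak p$ containing a prime number $p$. Finite covers of $X_{R_{\mathfrak p}}$ extend to $X$ by normalization, so $X_{R_{\mathfrak p}}$ is globally $+$-regular. By \cite[Corollary 6.9]{BMP23}, so is its base change to the completion $V$ of $R_{\mathfrak p}$. This base change satisfies Setting \ref{set:main}. All our conclusions are insensitive to enlarging the algebraically closed ground field.
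\end{remark}

\subsection{Cohomology and finite covers}
Our input from mixed characteristic is the following theorem of Bhatt.

\begin{theorem}[\cite{Bha20}]\label{thm:bhatt}
Let $X$ be a normal integral scheme, flat and projective over a discrete valuation ring $V$ of mixed characteristic $(0,p)$.
\begin{enumerate}
\item For every $N$ there is a finite cover $Y\to X$ such that the image of $H^i(X,\sO_X)$ lies in $p^NH^i(Y,\sO_Y)$ for all $i>0$.
\item If $V$ is complete, then the natural map
\[
\varinjlim_{h\colon Y\to X\ \mathrm{finite}} h_*\sO_Y\longrightarrow \varinjlim_{h\colon Y\to X\ \mathrm{alteration}}\myR h_*\sO_Y
\]
becomes an isomorphism after applying $-\otimes^L\bZ/p$.
\end{enumerate}
\end{theorem}

Part (1) follows by iterating \cite[Proposition 3.1(a)]{BMP23}, which provides a finite cover killing the higher cohomology of $\sO_X/p$. Part (2) is \cite[Theorem 3.12]{Bha20}, in the form used in the proof of \cite[Corollary 4.13]{BMP23}. Colimits of complexes are taken in the derived $\infty$-category.

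\subsection{Foliations}
Let $Y$ be a normal variety in characteristic zero. A \emph{foliation} is a saturated subsheaf of $T_Y$ closed under the Lie bracket. A dominant rational map $f\colon Y\dashrightarrow Z$ defines a foliation $\sF_f$, which is generically the kernel of $df$. Foliations of this form are called \emph{algebraic}. We may always choose $f$ so that the function field of $Z$ is algebraically closed in that of $Y$.

\begin{theorem}[{\cite[Theorem 1.1]{CP19}; see also \cite{BM16}}]\label{thm:cp}
Let $\sF\neq0$ be a foliation on a smooth projective variety over an algebraically closed field of characteristic zero. Suppose that $\mu_{\alpha,\min}(\sF)>0$ for some movable curve class $\alpha$. Then $\sF$ is algebraic, and the closure of its general leaf is rationally connected.
\end{theorem}

The same holds on a normal projective variety when $\alpha$ is a product of ample classes. To see this, pull $\alpha$ back to a resolution, where it has degree zero on the exceptional divisors.

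\begin{definition}
A dominant morphism $f\colon U\to Z$ from a smooth variety to a normal variety of dimension $d\geq 1$ is a \emph{regular fibration} if its generic fiber is geometrically integral and $\sF_f$ is a subbundle of $T_U$. In this case we set
\[
\sL_f=\det(T_U/\sF_f)^{\vee}\subseteq\Omega^d_U .
\]
\end{definition}

A regular fibration need not be smooth. It may have multiple fibers or contract divisors, and both contribute to $\sL_f$.

\section{Stable functionals}

In this section we work in Setting \ref{set:main}. We assemble splittings of all alterations of $X$ into one linear map, and then bound its poles.

\begin{definition}
A \emph{stable functional} on $X$ is an $F$-linear map $\phi\colon\overline F\to F$ with $\phi(1)\neq0$ and the following property. For every alteration $h\colon Y\to X$, the restriction of $\phi$ to the function field of $Y$ is the generic stalk of a morphism $\myR h_*\sO_Y\to\sO_X$.
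\end{definition}

Taking $Y=X$ shows that $\phi(1)\in V$.

\subsection{Existence and first consequences}
The next argument follows \cite[Lemma 4.8 and Corollary 4.13]{BMP23}. We use the dualizing complex in place of $K_X$, which removes the $\bQ$-Cartier assumption made there.

\begin{proposition}\label{prop:exist}
There is a stable functional on $X$.
\end{proposition}

\begin{proof}
Let $\omega_X^\bullet$ be the normalized dualizing complex. For an alteration $h\colon Y\to X$ put
\[
D_h=H^0\myR\Gamma_{\fram}\myR\Gamma\big(X,\myR h_*\sO_Y\otimes^L\omega_X^\bullet\big).
\]
Local duality and Grothendieck duality give
\[
\Hom_V(D_h,K/V)=\Hom(\myR h_*\sO_Y\otimes^L\omega_X^\bullet,\omega_X^\bullet)=\Hom(\myR h_*\sO_Y,\sO_X).
\]
Multiplication by $p$ is invertible on the cone of the map in Theorem \ref{thm:bhatt}(2), and $\myR\Gamma_\fram$ kills every complex with this property. The functors defining $D_h$ commute with filtered colimits. Hence the colimit $D_\infty$ of the $D_h$ over finite covers agrees with the colimit over alterations.

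Choose $0\neq c\in\myB^0(X,\sO_X)$ and view it as a map $D_{\mathrm{id}}\to K/V$. It factors through $D_h$ for every finite $h$, so it vanishes on the kernel of $D_{\mathrm{id}}\to D_\infty$. Since $K/V$ is injective, it extends to $D_\infty$. The extension is a compatible system of morphisms $\myR h_*\sO_Y\to\sO_X$. Their generic stalks define $\phi$, and $\phi(1)=c$.
\end{proof}

\begin{lemma}\label{lem:basechange}
Let $K_0/K$ be a finite extension with valuation ring $V_0$, and let $X_0$ be the normalization of $X\otimes_VV_0$. Then $X_0$ satisfies Setting \ref{set:main} over $V_0$.
\end{lemma}

\begin{proof}
Only the non-vanishing of $\myB^0$ needs proof. The finite morphism $X_0\to X$ is \'etale after inverting $p$. So there is $b$ with
\[
\mathcal Hom_{\sO_X}(\sO_{X_0},\sO_X)\subseteq p^{-b}\sO_{X_0}\cdot\Tr .
\]
Fix $0\neq c\in\myB^0(X,\sO_X)$, and let $Y\to X_0$ be a finite cover. There is an $\sO_X$-linear map $\sO_Y\to\sO_X$ sending $1$ to $c$. It is the composition of an $\sO_{X_0}$-linear map $\psi\colon\sO_Y\to p^{-b}\sO_{X_0}$ with the trace. The element $t=\psi(1)\in K_0$ has trace $c$, so $c/t\in V_0$. Thus $p^b(c/t)\psi$ maps $\sO_Y$ to $\sO_{X_0}$ and sends $1$ to $p^bc$. This shows that $p^bc\in\myB^0(X_0,\sO_{X_0})$.
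\end{proof}

\begin{corollary}\label{cor:rational}
The variety $\Xb$ has rational singularities, and $H^i(\Xb,\sO_{\Xb})=0$ for $i>0$.
\end{corollary}

\begin{proof}
A projective resolution $h\colon Y\to X_K$ is the generic fiber of an alteration of $X$. Since $c=\phi(1)$ is invertible in $K$, the map $\sO_{X_K}\to\myR h_*\sO_Y$ has a left inverse. By \cite[Theorem 1]{Kov00}, the existence of such an inverse implies that the singularities are rational.

For $i>0$, Theorem \ref{thm:bhatt}(1) shows that $cH^i(X,\sO_X)\subseteq p^NH^i(X,\sO_X)$ for all $N$. As $H^i(X,\sO_X)$ is finitely generated over $V$, it is killed by $c$.
\end{proof}

\subsection{Poles on birational models}
Fix a stable functional $\phi$. We need a rough bound for its poles on integral models, and a precise one on the generic fiber.

\begin{lemma}\label{lem:rough}
Let $\pi\colon X'\to X$ be a projective birational morphism with $X'$ normal. There is a coherent subsheaf $\sG\subseteq F$ on $X'$, equal to $\sO_{X'}$ wherever $\pi$ is an isomorphism, with the following property. If $x\in X'$ and $y\in\overline F$ is integral over $\sO_{X',x}$, then $\phi(y)\in\sG_x$.
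\end{lemma}

\begin{proof}
Let $\sG$ be the image of the coherent sheaf $\mathcal H^0(\pi^!\sO_X)$ in its generic stalk $F$. For a finite cover $\rho\colon Y\to X'$, the morphism $\myR\pi_*\rho_*\sO_Y\to\sO_X$ inducing $\phi$ is adjoint to a morphism $\rho_*\sO_Y\to\pi^!\sO_X$. Taking $\mathcal H^0$ gives $\phi(\rho_*\sO_Y)\subseteq\sG$.
\end{proof}

For a finite extension $F_1$ of $F$ in $\overline F$, there is a unique $u_{F_1}\in F_1$ with $\phi(y)=\Tr_{F_1/F}(u_{F_1}y)$ for all $y\in F_1$.

\begin{definition}
Let $\mu\colon U\to X_K$ be a birational morphism from a smooth quasi-projective variety. A divisor $G$ on $U$ \emph{bounds} $\phi$ if, for every projective alteration $h\colon Y\to U$ with $Y$ smooth and with function field $F_1$, we have an inclusion of sheaves of rational $n$-forms
\[
u_{F_1}\cdot h^*\big(\omega_U(-G)\big)\subseteq\omega_Y .
\]
\end{definition}

\begin{lemma}\label{lem:bounds}
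\leavevmode
\begin{enumerate}
\item If $U$ is a smooth open subset of $X_K$, then $G=0$ bounds $\phi$.
\item Let $\mu$ be a projective resolution which is an isomorphism over the smooth locus, and suppose that the preimage of the singular locus is a divisor $G_0$. Then some multiple $G=aG_0$ bounds $\phi$. The same $a$ works for every stable functional, and after every finite extension of $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $h^!\sO_U(G)=\omega_Y\otimes h^*(\omega_U^{-1}(G))$, and at the generic point the counit of duality is the field trace. It therefore suffices to show that $\phi|_{F_1}$ is the generic stalk of a morphism $\myR h_*\sO_Y\to\sO_U(G)$.

In (1), the morphism $h$ is the restriction to $U$ of an alteration of $X$, so this holds by definition.

In (2), the morphism $\mu\circ h$ is the generic fiber of an alteration of $X$. By adjunction $\phi|_{F_1}$ comes from a morphism $\myR h_*\sO_Y\to\mu^!\sO_{X_K}$. The source lives in degrees at most $n$, so this factors through the bounded coherent complex $\mathcal P=\tau_{\leq n}\mu^!\sO_{X_K}$. Away from $G_0$ we have $\mathcal P=\sO_U$, and
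\[
\Hom\big(\mathcal P|_{U\setminus G_0},\sO_{U\setminus G_0}\big)=\varinjlim_a\Hom\big(\mathcal P,\sO_U(aG_0)\big).
\]
Hence the identification extends to a morphism $\mathcal P\to\sO_U(aG_0)$ for some $a$. This morphism does not involve $\phi$ or $h$, and it can be pulled back along field extensions.
\end{proof}

\section{Restricting stable functionals to curves}

The goal of this section is Theorem \ref{thm:restriction}, the main technical result of the paper. We begin with two lemmas, one arithmetic and one geometric.

\subsection{Splittings on arithmetic surfaces}
The first lemma extends the vanishing of $+$-stable canonical forms in \cite[Example 4.14 and Remark 4.15]{BMP23} to twists by $\bQ$-effective divisors.

\begin{lemma}\label{lem:curve}
Let $\sC$ be a regular flat projective curve over a discrete valuation ring $V'$ of mixed characteristic $(0,p)$. Assume that its generic fiber $C$ is geometrically connected, with function field $M$. Let $\sD$ be a divisor on $\sC$ such that a positive multiple of $K_C-\sD|_C$ is linearly equivalent to an effective divisor, and let $0\neq c\in M$.

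Then there is a finite cover $\rho\colon\sC_1\to\sC$ such that no $\sO_\sC$-linear map $\rho_*\sO_{\sC_1}\to\sO_\sC(\sD)$ sends $1$ to $c$.
\end{lemma}

\begin{proof}
We may assume that $c\in H^0(\sC,\sO_\sC(\sD))$. Put $\sM=\omega_{\sC/V'}(-\sD)$, and use the same letter for its pullbacks. By Serre duality on $C$, the map
\[
\ell\colon H^1(\sC,\sM)\xrightarrow{\ c\ }H^1(\sC,\omega_{\sC/V'})\longrightarrow V'
\]
is nonzero.

Extracting a root of a section and multiplying by a power of $p$, we find a finite cover $\sC_0\to\sC$ on which $\sM$ has a nonzero section $\sigma$. The map $\sigma\colon H^1(\sC_0,\sO_{\sC_0})\to H^1(\sC_0,\sM)$ is surjective after inverting $p$, so its cokernel is killed by some $p^a$. Choose $N$ so large that the image of $p^a\ell$ is not contained in $p^NV'$. Apply Theorem \ref{thm:bhatt}(1) to $\sC_0$ and $N$ to obtain a finite cover $\sC_1\to\sC_0$. Then the image of $p^aH^1(\sC,\sM)$ lies in $p^NH^1(\sC_1,\sM)$.

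If a map $\rho_*\sO_{\sC_1}\to\sO_\sC(\sD)$ sent $1$ to $c$, then tensoring it with $\sM$ would show that $\ell$ factors through $H^1(\sC_1,\sM)$. This contradicts the choice of $N$.
\end{proof}

\subsection{Forms transverse to a fibration}
An $n$-form cannot be usefully restricted to a proper subvariety. For covers which come from the base of a fibration, the second lemma lets us replace it by a $d$-form.

\begin{lemma}\label{lem:forms}
Let $f\colon U\to Z$ be a regular fibration over a field of characteristic zero, and let $Z_1\to Z$ be a finite cover. Let $U_1$ be the normalization of the component of $U\times_ZZ_1$ dominating $U$. Let $Y\to U_1$ be a resolution, and write $h\colon Y\to U$ for the induced map. If a rational function $u$ on $Y$ satisfies $u\cdot h^*\omega_U\subseteq\omega_Y$, then $u\cdot h^*\sL_f\subseteq\Omega^d_Y$.
\end{lemma}

\begin{proof}
We may descend the data to a finitely generated field and extend scalars to $\bC$. The assertion is then local on $U$ in the analytic topology. By the Frobenius theorem, every point has a neighborhood $B\times P$, a product of polydiscs with coordinates $z_1,\dots,z_d$ and $y_1,\dots,y_{n-d}$, on which $\sF_f$ is tangent to the fibers of the projection to $B$. The forms
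\[
\lambda=dz_1\wedge\dots\wedge dz_d\qquad\text{and}\qquad\lambda\wedge dy_1\wedge\dots\wedge dy_{n-d}
\]
generate $\sL_f$ and $\omega_U$, respectively.

Since $df$ vanishes on $\sF_f$, the restriction of $f$ to $B\times P$ factors through $B$. Thus the preimage of $B\times P$ in $U_1$ has the form $B_1\times P$, with $B_1$ normal and finite over $B$. Shrinking $B$, choose a resolution $\widetilde B\to B_1$. Both $h^{-1}(B\times P)$ and $\widetilde B\times P$ are resolutions of $B_1\times P$. So a meromorphic form is holomorphic on one of them if and only if it is holomorphic on the other.

In local coordinates $\tilde z_i$ on $\widetilde B$, write $u\lambda=u'\,d\tilde z_1\wedge\dots\wedge d\tilde z_d$, where $u'$ is meromorphic on $\widetilde B\times P$. By hypothesis $u\lambda\wedge dy_1\wedge\dots\wedge dy_{n-d}$ is holomorphic. Hence $u'$ is holomorphic, and so is $u\lambda$.
\end{proof}

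\subsection{The restriction theorem}

\begin{setting}\label{set:fib}
In Setting \ref{set:main}, let $\mu\colon U\to X_K$ and $G$ be as in either case of Lemma \ref{lem:bounds}. Let $U^\circ\subseteq U$ be the preimage of the smooth locus of $X_K$. Let $f\colon U\to Z$ be a regular fibration over $K$, with $\dim Z=d$.
\end{setting}

By a \emph{family of curves} we mean a smooth projective morphism of smooth varieties whose fibers are geometrically connected curves.

\begin{theorem}\label{thm:restriction}
In Setting \ref{set:fib}, let $W\to T$ be a family of curves over $K$ with $\dim W=d$ and with generic fiber $C$. Let $g\colon W\to U$ be a morphism such that $g(W)$ meets $U^\circ$ and $f\circ g$ is dominant. Then no positive power of $g^*(\sL_f(-G))|_C$ has a nonzero section.
\end{theorem}

\begin{proof}
Fix a stable functional $\phi$ and put $c=\phi(1)$. Let $E$ and $M$ be the function fields of $Z$ and $W$, so that $M/E$ is finite. Let $\overline E$ be the algebraic closure of $E$ in $\overline F$.

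Let $\eta\in U^\circ\subseteq X$ be the image of the generic point of $W$. Since $f\circ g$ is dominant, we have $E\subseteq\sO_{X,\eta}$. Therefore $\phi(\overline E)\subseteq\sO_{X,\eta}$, and we may define an $M$-linear map
\[
\phi_M\colon M\otimes_E\overline E\to M,\qquad m\otimes y\mapsto m\cdot g^*\phi(y).
\]
It sends $1$ to $c$. We will bound its poles on a model of $C$.

\medskip\noindent\emph{Step 1: Horizontal poles.}
The morphism $f\circ g$ is generically \'etale, and $\eta\notin\Supp G$. So pullback of $d$-forms identifies $g^*(\sL_f(-G))$ with $\omega_W(-D)$ for a divisor $D$ on $W$. In particular,
\begin{equation}\label{eq:KD}
\sO_C(K_C-D|_C)\cong g^*(\sL_f(-G))|_C .
\end{equation}
We claim that if $w\in W$ has codimension one and $y\in M\otimes_E\overline E$ is integral over $\sO_{W,w}$, then
\begin{equation}\label{eq:horizontal}
\phi_M(y)\in\sO_W(D)_w .
\end{equation}

Choose a finite extension $E_1$ of $E$ with $y\in M\otimes_EE_1$. As $E$ is algebraically closed in $F$, the ring $F_1=F\otimes_EE_1$ is a subfield of $\overline F$. Put $u=u_{F_1}$. Let $h\colon Y\to U$ come from a projective resolution of the normalization of $U$ in $F_1$, chosen to be an isomorphism over its smooth locus.

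Over $\sO_{X,\eta}$, the morphism $h$ is given by the finite \'etale algebra $\sO_{X,\eta}\otimes_EE_1$. The trace form of this algebra is perfect, so $u$ belongs to it. Let $\bar u$ be the image of $u$ in $M\otimes_EE_1$. Since traces commute with base change,
\[
\phi_M(y)=\Tr_{(M\otimes_EE_1)/M}(\bar uy).
\]

Let $\lambda$ generate $\sL_f(-G)$ near $g(w)$. We apply Lemma \ref{lem:bounds}, and then Lemma \ref{lem:forms} to the product of $u$ with a local equation of $G$. This shows that $u\cdot h^*\lambda$ is a regular $d$-form on $Y$ over a neighborhood of $g(w)$.

Let $W_1$ be the normalization of $W$ in $M\otimes_EE_1$, which may be disconnected. Since $h$ is proper, the natural $U$-morphism $\Spec(M\otimes_EE_1)\to Y$ extends over the codimension one points of $W_1$. Pulling back, we see that $\bar u\cdot g^*\lambda$ is regular at all points of $W_1$ above $w$. The same is then true of $y\bar u\cdot g^*\lambda$. The trace of a regular top form under a finite morphism is regular in codimension one. Hence $\phi_M(y)\cdot g^*\lambda\in\omega_{W,w}$, which is \eqref{eq:horizontal}.

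\medskip\noindent\emph{Step 2: Vertical poles.}
Choose a transcendence basis of $K(T)$ over $K$, and extend the associated Gauss valuation to $K(T)$. We obtain a discrete valuation ring $V'$ whose residue field has transcendence degree $d-1$ over $V/\fram$. By \cite{Lip78}, the curve $C$ has a regular projective model $\sC$ over $V'$.

Let $\sO_\nu\subseteq M$ be the local ring of a component of the special fiber of $\sC$. We claim that there is an integer $b$ such that
\begin{equation}\label{eq:vertical}
\phi_M(y)\in p^{-b}\sO_\nu\quad\text{for all $y\in M\otimes_E\overline E$ integral over $\sO_\nu$.}
\end{equation}

The ring $A=\sO_\nu\cap E$ is a discrete valuation ring. Because $M/E$ is finite, its residue field has transcendence degree $d$ over $V/\fram$. Choose $t_1,\dots,t_d\in A$ with algebraically independent residues, and let $\mathcal Z$ be the normalization in $E$ of the corresponding copy of $(\bP^1_V)^d$. The ring $A$ lies over the Gauss valuation of $K(t_1,\dots,t_d)$, so it is a local ring of $\mathcal Z$.

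Let $X'$ be the normalized graph of $X\dashrightarrow\mathcal Z$. The morphism $X'\to X$ is an isomorphism near $\eta$, because $E\subseteq\sO_{X,\eta}$. By properness, $\Spec M\to X'$ extends to $\Spec\sO_\nu\to X'$. Let $x$ be the image of the closed point. It lies over the center of $A$ on $\mathcal Z$, and so
\[
A\subseteq\sO_{X',x}\subseteq\sO_{X,\eta}.
\]
Let $A^+$ be the integral closure of $A$ in $\overline E$. By Lemma \ref{lem:rough}, the set $\phi(A^+)$ lies in $\sG_x$. This is a finitely generated $\sO_{X',x}$-submodule of $\sG_\eta=\sO_{X,\eta}$. Since $g^*$ maps $\sO_{X',x}$ into $\sO_\nu$, there is $b_0$ such that
\[
\phi_M(\sO_\nu\otimes_AA^+)\subseteq p^{-b_0}\sO_\nu .
\]

It remains to pass to the integral closure. Let $B$ be the integral closure of $A$ in $M$. It is finite and free over $A$, with nonzero discriminant $\delta$, and $\sO_\nu$ is a localization of $B$. If $y$ is integral over $B$, then the traces of the elements of $yB$ from $M\otimes_E\overline E$ to $\overline E$ lie in $A^+$. Therefore $\delta y\in B\otimes_AA^+$. After localizing, we find that $\delta y\in\sO_\nu\otimes_AA^+$ whenever $y$ is integral over $\sO_\nu$. This proves \eqref{eq:vertical}.

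\medskip\noindent\emph{Step 3: Conclusion.}
Choose one $b$ which works for all components of the special fiber. Let $\sD$ be the sum of $b\operatorname{div}(p)$ and the closure of $D|_C$ in $\sC$.

Let $\rho\colon\sC_1\to\sC$ be any finite cover, with function field $M_1$. We have
\[
M\otimes_E\overline E=\prod_{\tau\colon M\to\overline E}\overline E,
\]
where $\tau$ runs over the $E$-embeddings. Extending each $\tau$ to $M_1$ gives a homomorphism of $M$-algebras $\iota\colon M_1\to M\otimes_E\overline E$. The map $\phi_M\circ\iota$ is $M$-linear and sends $1$ to $c$. By \eqref{eq:horizontal} and \eqref{eq:vertical}, it maps $\rho_*\sO_{\sC_1}$ into $\sO_\sC(\sD)$ in codimension one, and hence everywhere.

Neither $\sD$ nor $c$ depends on $\rho$. The theorem now follows from Lemma \ref{lem:curve} and \eqref{eq:KD}.
\end{proof}

\begin{corollary}\label{cor:covering}
In Setting \ref{set:fib}, let $W\to S$ be a family of curves over $\overline K$, with generic fiber $C$. Let $g\colon W\to U_{\overline K}$ be a dominant morphism such that $f\circ g$ does not contract $C$. Then $g^*(\sL_f(-G))|_C$ has degree at most zero and is not torsion.
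\end{corollary}

\begin{proof}
Otherwise some positive power of this line bundle has a nonzero section on $C$. By semicontinuity, it has one on every fiber of $W\to S$.

Let $w\in W$ be a general closed point, with images $s\in S$ and $z\in Z_{\overline K}$. Then $g(w)\in U^\circ_{\overline K}$, and $T_wW\to T_zZ_{\overline K}$ is surjective and nonzero on the tangent line of the fiber. So $T_sS$ surjects onto the quotient of $T_zZ_{\overline K}$ by the image of that line. Choose a smooth locally closed subvariety $T\subseteq S$ through $s$ whose tangent space maps isomorphically onto this quotient. Then $W_T=W\times_ST$ has dimension $d$ and dominates $Z_{\overline K}$.

By Lemmas \ref{lem:basechange} and \ref{lem:bounds}, we may replace $K$ by a finite extension over which $W_T\to T$ and $g|_{W_T}$ are defined. This contradicts Theorem \ref{thm:restriction}.
\end{proof}

\section{Positivity of the tangent sheaf}

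We now prove Theorems A and B. Each uses one case of Lemma \ref{lem:bounds}.

\begin{theorem}\label{thm:ample}
In Setting \ref{set:main}, let $H_1,\dots,H_{n-1}$ be ample divisors on $\Xb$, and put $\alpha=H_1\cdots H_{n-1}$. Then $\mu_{\alpha,\min}(T_{\Xb})>0$.
\end{theorem}

\begin{proof}
If $n=1$, then $\Xb=\bP^1$ by Corollary \ref{cor:rational}. So assume that $n\geq2$. We may also assume that the $H_i$ are very ample.

\medskip\noindent\emph{Step 1: Constructing a fibration.}
Suppose that the theorem fails. Let $\sF$ be the largest term of the Harder--Narasimhan filtration of $T_{\Xb}$ with $\mu_{\alpha,\min}(\sF)>0$, or $\sF=0$ if there is none. Then $\mathcal Q=T_{\Xb}/\sF$ is nonzero and torsion-free, and $\mu_{\alpha,\max}(\mathcal Q)\leq0$.

In characteristic zero the minimal slope is additive on tensor products. Hence the map $\sF\otimes\sF\to\mathcal Q$ induced by the Lie bracket vanishes, and $\sF$ is a foliation. By Theorem \ref{thm:cp}, we have $\sF=\sF_f$ for a dominant rational map $f\colon\Xb\dashrightarrow Z$. We take $Z$ normal and projective, with function field algebraically closed in that of $\Xb$. If $\sF=0$, we take $f$ to be the identity.

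Let $U\subseteq\Xb^{\sm}$ be the open subset where $f$ is defined and $\mathcal Q$ is locally free. Its complement has codimension at least two, and $f|_U$ is a regular fibration. By Lemma \ref{lem:basechange}, we may assume that these data are defined over $K$. We are then in Setting \ref{set:fib} with $G=0$, and
\begin{equation}\label{eq:nonneg}
c_1(\sL_f)\cdot\alpha=-c_1(\mathcal Q)\cdot\alpha\geq0 .
\end{equation}

\medskip\noindent\emph{Step 2: Restricting to a surface.}
Let $\Sigma$ be the geometric generic complete intersection of members of $|H_1|,\dots,|H_{n-2}|$; if $n=2$, let $\Sigma=\Xb$. Put $H=H_{n-1}|_\Sigma$. By Bertini's theorem, $\Sigma$ is a normal surface with rational singularities, $\Sigma\cap U$ is smooth, and $\Sigma\setminus U$ is finite.

On a projective variety with rational singularities and of dimension at least three, Kodaira vanishing gives $H^2(\sO(-H_i))=0$. Corollary \ref{cor:rational} and induction on the number of hyperplane sections therefore give
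\[
H^1(\Sigma,\sO_\Sigma)=0 .
\]

Let $L$ be a Weil divisor on $\Sigma$ representing $\sL_f|_{\Sigma\cap U}$. Rational surface singularities are $\bQ$-factorial \cite[Proposition 17.1]{Lip69}, so $rL$ is Cartier for some $r>0$. Choose $k$ so that $kH+rL$ and $kH-rL$ are very ample.

\medskip\noindent\emph{Step 3: Three families of curves.}
Consider general members of the three linear systems
\[
|H|,\qquad |kH+rL|,\qquad |kH-rL| .
\]
They are smooth, connected, and contained in $U$. Spreading out over the parameter space of $\Sigma$, we obtain three families of curves which dominate $U$. In each family, the tangent vector of a general curve at a general point is a general tangent vector of $U$. So $f$ does not contract these curves, and Corollary \ref{cor:covering} applies.

The first family gives $L\cdot H\leq0$, and hence $L\cdot H=0$ by \eqref{eq:nonneg}. The other two give $\pm L^2\leq0$, and hence $L^2=0$. By the Hodge index theorem, $L$ is numerically trivial. Since $H^1(\Sigma,\sO_\Sigma)=0$, it is torsion. Thus $\sL_f$ is torsion on the generic curve of the first family, contradicting Corollary \ref{cor:covering}.
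\end{proof}

We call a Weil divisor on $\Xb$ \emph{pseudo-effective} if it is the pushforward of a pseudo-effective divisor on a resolution.

\begin{theorem}\label{thm:psef}
In Setting \ref{set:main}, the divisor $-K_{\Xb}$ is pseudo-effective, and $-K_{\Xb}\cdot H^{n-1}>0$ for every ample divisor $H$.
\end{theorem}

\begin{proof}
The inequality follows from Theorem \ref{thm:ample}. Let $\mu\colon U\to X_K$ and $G$ be as in Lemma \ref{lem:bounds}(2). The identity of $U$ is a regular fibration with $\sL_{\mathrm{id}}=\omega_U$. By Corollary \ref{cor:covering}, the divisor $G-K_U$ has non-negative degree on every covering family of curves on $U_{\overline K}$. On a smooth projective variety this characterizes pseudo-effectivity \cite[Theorem 0.2]{BDPP13}. Since $G$ is exceptional, $\mu_*(G-K_U)=-K_{X_K}$.
\end{proof}

\section{Applications to curves and fundamental groups}

The passage from positivity of the tangent sheaf to very free curves, and from such curves to fundamental groups, is due to Jovinelly, Lehmann and Riedl \cite{JLR25}. The case we need is short, so we include the argument.

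\begin{proposition}[cf.\ \cite{JLR25}]\label{prop:jlr}
Let $U$ be a smooth quasi-projective variety over an algebraically closed field $k$ of characteristic zero. Suppose that $s_0\colon C\to U$ is a morphism from a smooth projective connected curve such that $s_0^*T_U$ is ample. Then there is a very free morphism $C\to U$. If $k=\bC$, then $\pi_1(U(\bC))$ is finite.
\end{proposition}

\begin{proof}
If $s\colon C\to U$ is very free, then Serre duality gives
\begin{equation}\label{eq:free}
H^1(C,s^*T_U(-D))=0\quad\text{for every effective divisor $D$ of degree at most $2$.}
\end{equation}

Spread out $s_0$ over a finitely generated subring $A\subseteq k$, so that $C$ and $U$ are smooth over $A$ and $s_0^*T_{U/A}$ is relatively ample. The very free morphisms form an open subscheme $N$ of $\Mor_A(C,U)$. By \eqref{eq:free} and deformation theory \cite[II.1.7]{Kol96}, the scheme $N$ is smooth over $A$.

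Consider a closed point of $\Spec A$, with residue field $\mathbb F_q$. Over this point, the $\bQ$-twist of $s_0^*T_U$ by a divisor of degree $-\varepsilon$ is nef for some rational $\varepsilon>0$. After composing $s_0$ with the $e$-th iterate of the $q$-power Frobenius of $C$, every quotient bundle of the pulled back tangent bundle has slope at least $\varepsilon q^e$. For large $e$ the composition is therefore very free. So $N$ is nonempty. Being smooth over $A$, it has a $k$-point $s$.

Now let $k=\bC$. Choose distinct points $P,Q\in C$. Let $N_P$ be the connected component containing $s$ of the space of very free morphisms which send $P$ to $s(P)$. By \eqref{eq:free}, the space $N_P$ is smooth and evaluation at $Q$ is a smooth morphism $e_Q\colon N_P\to U$. For a dominant morphism of smooth varieties, the image of the fundamental group has finite index \cite[Proposition 2.10]{Kol95}. On the other hand, a path from $Q$ to $P$ in $C$ gives a homotopy from $e_Q$ to a constant map. Thus the trivial subgroup has finite index in $\pi_1(U(\bC))$.
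\end{proof}

\begin{theorem}\label{thm:free}
In Setting \ref{set:main}, we have $H^0(\Xb^{\sm},\Omega^{\otimes j})=0$ for all $j\geq1$, and $\Xb^{\sm}$ carries a very free curve. The smooth locus of every complex model of $\Xb$ has finite topological fundamental group.
\end{theorem}

\begin{proof}
Let $Y$ be $\Xb$ or one of its complex models. Fix a very ample divisor $H$ defined over the common field of definition. Harder--Narasimhan filtrations commute with field extensions, so Theorem \ref{thm:ample} gives $\mu_{H^{n-1},\min}(T_Y)>0$.

Let $C\subseteq Y^{\sm}$ be a general complete intersection curve of sufficiently high degree. By Flenner's theorem \cite{Fle84}, the Harder--Narasimhan factors of $T_Y$ restrict to semistable bundles on $C$. These have positive degree, so they are ample \cite{Har71}. Hence $T_Y|_C$ is ample.

A section of $\Omega^{\otimes j}$ on $Y^{\sm}$ vanishes on every such curve. As these curves cover a dense subset, the section is zero. The remaining assertions follow from Proposition \ref{prop:jlr}.
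\end{proof}

Together with Remark \ref{rem:reduce}, this completes the proofs of Theorems A, B and C.

\begin{remark}\label{rem:rc}
To compare with \cite{OPTWX26}, apply Theorem \ref{thm:cp} to $\sF=T_{\Xb}$. This shows that Theorem A implies the rational connectedness of $\Xb$. There is no implication in the other direction. The rational surface $(A\times A)/\langle(i,i)\rangle$ from the introduction has numerically trivial canonical class, and its smooth locus has infinite fundamental group. Our results show that it has no model as in Setting \ref{set:main}.
\end{remark}

\end{document}
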